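\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{eg}[lem]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}
\newcommand\Zb{\mathbb Z}
\newcommand\Qb{\mathbb Q}
\newcommand\Cb{\mathbb C}
\newcommand\Fb{\mathbb F}
\newcommand\Lb{\bar\Lambda}
\newcommand\ep{\varepsilon}
\newcommand\Fr{\mathrm{Fr}}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\diag{diag}

\title[Finite orbits in positive characteristic]{Finite orbits of the Painlev\'e VI monodromy action in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Lisovyy--Tykhyy classification of finite orbits of the extended modular group to finite fields of bounded degree and large characteristic. Every orbit outside their list asymptotically fills all, one half or one quarter of a cubic surface over its field of definition. On Markoff surfaces the method yields Baragar's conjecture and the McCullough--Wanderley conjectures for all primes.
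\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The extended modular group of level two, $\Lb=\langle x,y,z\mid x^2=y^2=z^2=1\rangle$, acts on $k^3$ for any field $k$ and any $\omega=(\omega_X,\omega_Y,\omega_Z)\in k^3$:
\begin{align*}
x(X,Y,Z)&=(\omega_X-X-YZ,\,Y,\,Z),\\
y(X,Y,Z)&=(X,\,\omega_Y-Y-ZX,\,Z),\\
z(X,Y,Z)&=(X,\,Y,\,\omega_Z-Z-XY).
\end{align*}
Each orbit lies on one of the cubic surfaces
\begin{equation}\label{S}
S:\qquad XYZ+X^2+Y^2+Z^2-\omega_XX-\omega_YY-\omega_ZZ=D.
\end{equation}
The surface with $\omega=0$, $D=4$ is the \emph{Cayley cubic}. Two orbits are \emph{equivalent} if they are related by permutations of coordinates and by the group $K_4$ of double sign changes, applied both to the points and to $\omega$.

Over $\Cb$, the subgroup $\Lambda$ of words of even length describes analytic continuation of solutions of the sixth Painlev\'e equation. In order to find the algebraic solutions, Lisovyy and Tykhyy \cite[Theorem~1]{LT}, extending \cite{DM}, proved that every finite orbit in $\Cb^3$ is equivalent to one of the following:
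\begin{itemize}
\item[I.] a fixed point;
\item[II.] $\{(a,0,0),(b,0,0)\}$, with $\omega=(a+b,0,0)$;
\item[III.] $\{(1,0,0),(1,a,0),(1,0,a)\}$, with $\omega=(2,a,a)$;
\item[IV.] $\{(1,1,1),(a-2,1,1),(1,a-2,1),(1,1,a-2)\}$, with $\omega=(a,a,a)$;
\item[--] one of 45 exceptional orbits \cite[Table~4]{LT}, which have at most 72 points and whose coordinates and parameters are algebraic integers;
\item[--] an orbit on the Cayley cubic.
\end{itemize}
The analogous complex problem for spheres with more punctures has since been solved as well \cite{Ty,LLL,BM}.

In this paper $k=\bar\Fb_p$ with $p$ odd, so that every orbit is finite. We call an orbit, and each of its points, \emph{classical} if it is equivalent to an orbit I--IV with parameters in $k$, to the image of an exceptional orbit under a ring homomorphism $\bar\Zb\to k$, or to an orbit on the Cayley cubic. The problem is to find the remaining orbits.

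For the Markoff surface $\omega=0$, $D=0$, Baragar \cite{Ba} conjectured that the nonzero $\Fb_p$-points form one orbit. McCullough and Wanderley \cite{MW} made the corresponding conjecture for $\omega=0$ and all $D\ne4$. Baragar's conjecture was proved for large $p$ by Bourgain, Gamburd and Sarnak \cite{BGS} and Chen \cite{C1}. For $\omega=0$ and arbitrary $D$, transitivity is known when $24504480\nmid p^2-1$ (Martin \cite{Ma}) and when $p$ is large (Chen \cite{C2}, using \cite{KN}); Jiang \cite{Ji} shows that $p>10^{320}$ suffices. For arbitrary $\omega$, Kingsbury-Neuschotz \cite{KN} proved that the nonclassical $\Fb_p$-points form one, two or four orbits if $p$ belongs to a set of density one. For the other primes he bounds the size of a nonclassical orbit from below by a multiple of $(\log p)^{1/3}$, depending on the parameters. Besides $\omega=0$, one further family is known for all large $p$ \cite{CLM,KN}. All these theorems concern prime fields.

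We prove two results. Theorem~\ref{main} lists all orbits over $\Fb_{p^f}$, for all parameters and all $p>p_0(f)$. It implies that a nonclassical orbit in $\bar\Fb_p^{\,3}$ has at least $p^2/4-O(p)$ points, which is sharp. Theorem~\ref{markoff} settles the case $\omega=0$ over $\Fb_p$ for \emph{every} prime $p\ge5$. We do not make $p_0(f)$ explicit, and we do not know whether it can be chosen independent of $f$.

\medskip\noindent\textbf{Idea of classification.}
The absolute Galois group of a cyclotomic field acts on the profinite fundamental group of the four-punctured sphere, and hence on $S$. It may move an orbit, but it does not change the set of values taken by $X$, $Y$ or $Z$ on that orbit. On a conic $X=s$ it acts through a quotient of Jacobi sums reduced modulo $p$, whose image can be computed. An orbit that takes the value $s$ is thereby forced to take many values of $Y$, however small the orbits of $\langle y,z\rangle$ on this conic may be. Two such orbits then meet a common conic on which two of the involutions act transitively, or nearly so.

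\begin{rmk}
These Jacobi sums are an arithmetic counterpart of the Gamma factors in Jimbo's asymptotic formula \cite{Jim}. Degeneration to three-point covers and Galois conjugation were applied to the case $\omega=0$ in \cite{C2}, by way of stable reduction. The sieve in Subsection~\ref{common} adapts the ``endgame'' of \cite{BGS}. The obstructions that produce two or four orbits come from \cite{CLM,KN}.
\end{rmk}

\section{Finite orbits of $\Lb$}

\subsection{Fields of definition and double lines}
For a power $q$ of $p$ and $\ep=(\ep_X,\ep_Y,\ep_Z)\in K_4$, put $\Fr_{q,\ep}(P)=\ep P^q$, the power being taken coordinatewise. If this map fixes $\omega$, it commutes with $\Lb$.

\begin{defn}
An orbit has \emph{type} $(q,\ep)$ if $\Fr_{q,\ep}$ fixes $\omega$ and the points of the orbit, and $q$ is the least power of $p$ for which such an $\ep$ exists. We write $V_X(O)$, $V_Y(O)$, $V_Z(O)$ for the \emph{value sets} of the three coordinates on an orbit $O$.
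\end{defn}

Any other admissible $q$ is a power of the least one. An orbit not of the form I or II has a point with two nonzero coordinates, so its $\ep$ is unique.

The conic $X=s$ on $S$ is a double line exactly when
\begin{equation}\label{double}
s=2\eta,\qquad \eta=\pm1,\qquad \omega_Z=\eta\,\omega_Y,\qquad D=4-2\eta\,\omega_X-\omega_Y^2/4 .
\end{equation}
In that case we call the coordinate $X$ \emph{degenerate}. Put
\[
\Delta_X(X)=(X^2-4)(X^2-\omega_XX-D)+\omega_Y^2+\omega_Z^2-\omega_Y\omega_ZX .
\]
Here and below, every definition and statement has two more versions, obtained by permuting the coordinates.

\begin{lem}\label{deg}
Suppose that $S$ is not the Cayley cubic.
\begin{enumerate}
\item Each coordinate has at most one double line. If two coordinates are degenerate, then so is the third, and after a sign change $\omega=(a,a,a)$, $D=4-2a-a^2/4$ with $a\ne0$.
\item If $\Delta_X$ is a square in $k[X]$, then $Y$ or $Z$ is degenerate.
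\item If $\omega$ and $D$ are defined over $\Fb_q$ and $X=2$ is a double line, then the quadratic character of $2-X$ takes at most one nonzero value on each orbit in $S(\Fb_q)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) follows at once from \eqref{double}.

(2) Let $\Delta_X=(X^2-\omega_XX/2+c)^2$. Since $\Delta_X(\pm2)=(\omega_Y\mp\omega_Z)^2$, we have $(4+c,\omega_X)=\eta(\omega_Y,\omega_Z)$ with $\eta=\pm1$, possibly after exchanging $Y$ and $Z$. The coefficient of $X^2$ gives $D=4-2\eta\omega_Y-\omega_X^2/4$. So $Y=2\eta$ is a double line.

(3) The first coordinates $X,X'$ of $P$ and $x(P)$ satisfy $(2-X)(2-X')=(Y+Z-\omega_Y/2)^2$. Points of the double line are fixed by $y$ and $z$. A shortest chain of involutions joining two points off this line therefore avoids it.
\end{proof}

\subsection{Suborbits of two involutions}
Let $s=\lambda+\lambda^{-1}\neq\pm2$, and define $c_Y,c_Z$ by
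\begin{equation}\label{centre}
2c_Y+sc_Z=\omega_Y,\qquad sc_Y+2c_Z=\omega_Z .
\end{equation}
Substitution shows that the conic $X=s$ is given by
\begin{equation}\label{uv}
Y=c_Y+u+v,\qquad Z=c_Z-\lambda u-\lambda^{-1}v,\qquad uv=\frac{\Delta_X(s)}{(s^2-4)^2},
\end{equation}
and that $z(u,v)=(v,u)$ and $zy(u,v)=(\lambda^2u,\lambda^{-2}v)$. The discriminant $Q(X,Y)$ of \eqref{S} with respect to $Z$ satisfies
\begin{equation}\label{Q}
Q(s,Y)=(s^2-4)\bigl((Y-c_Y)^2-4uv\bigr).
\end{equation}
Note that $Q(X,r)$ vanishes identically in $X$ only if $Y=r$ is a double line.

We call $s$ \emph{regular} if $s\ne\pm2$ and $\Delta_X(s)\ne0$. The group $k^*$ then acts simply transitively on the conic by $g\cdot(u,v)=(gu,g^{-1}v)$. Let $\mu_n\subset k^*$ be the group of $n$th roots of unity.

\begin{lem}\label{conic}
Let $q>3$, let $s$ be regular, and suppose that $\Fr_{q,\ep}$ fixes $\omega$ and preserves the conic $X=s$.
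\begin{enumerate}
\item Its fixed points on the conic form one orbit of $\mu_{q-\delta}$, where $\delta=\pm1$ and $\lambda^{2(q-\delta)}=1$.
\item If $\lambda$ has order $2(q+1)$, then $zy$ permutes these points transitively.
\item If $\ep=1$ and $\lambda$ has order $q+1$, then $zy$ has two orbits on them. The involution $z$ exchanges these orbits if $\Delta_X(s)$ is a nonsquare in $\Fb_q$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $\Fr_{q,\ep}$ has degree $q$, so it has the form $u\mapsto Cu^{\delta q}$. It commutes with $zy$, which gives (1). In (2) and (3) we must have $\delta=-1$, and the number of orbits of $zy$ follows. If in (3) $z$ preserves the orbit of $(u,v)$, then $v=g^2u$ with $g\in\mu_{q+1}$. The point $(gu,gu)$ is then rational, so $2gu\in\Fb_q$ and $uv$ is a square in $\Fb_q$.
\end{proof}

\subsection{Main technical lemma}
Fix a prime $\mathfrak p$ of $\bar\Zb\subset\Cb$ with residue field $k$. Each element of $k^*$ lifts uniquely to a complex root of unity of order prime to $p$, which we denote by the same letter. Write the roots of $\Delta_X$ as $\beta_i+\beta_i^{-1}$, $i=1,\dots,4$, and let $s=\lambda+\lambda^{-1}$ be regular. For $t$ prime to the orders of $\lambda$ and the $\beta_i$, put
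\begin{equation}\label{h}
h_s(t)=\frac12\sgn(\im\lambda^t)\sum_{i=1}^4\sgn(\re\lambda^t-\re\beta_i^t),\qquad
H_s(t)=\sum_{j\ge1}\frac{h_s(tp^j)}{p^j}.
\end{equation}
Then $h_s(t)\in\{0,\pm1,\pm2\}$, and $H_s(t)$ is rational because the sequence $h_s(tp^j)$ is periodic. Let $n_s$ be the least common denominator of all the $H_s(t)$. It is prime to $p$.

\begin{lem}\label{key}
Let $P$ be a point of an orbit $O$, with $s=X(P)$ regular. For every $g\in\mu_{n_s}$, the orbit of $g\cdot P$ has the same three value sets as $O$. In particular, $Y(g\cdot P)\in V_Y(O)$ and $Z(g\cdot P)\in V_Z(O)$.
\end{lem}

\begin{proof}
\emph{Step 1: representations.}
Let $\pi$ be the fundamental group of a sphere with four punctures. The $SL_2(k)$-characters of $\pi$ with boundary traces $T_x,T_y,T_z,T_\infty$ are the points of \eqref{S} with
\[
\omega_X=T_xT_\infty+T_yT_z\ \text{ (and cyclically)},\qquad D=4-\sum T_\nu^2-\prod T_\nu .
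\]
The coordinates are the traces of three simple closed curves, and $\Lambda$ acts as the pure mapping class group $\Gamma$; see \cite{LT,CL}. One checks that
\[
\Delta_X(X)=\kappa(X;T_y,T_z)\,\kappa(X;T_x,T_\infty),\qquad \kappa(X;a,b)=X^2-abX+a^2+b^2-4 .
\]
Recall that a pair of matrices with traces $a,b$, whose product has trace $X$, is irreducible if and only if $\kappa(X;a,b)\ne0$. It is then determined up to conjugation by these traces.

Every $S$ arises in this way. Indeed, split $\Delta_X$ into two monic quadratics, and take $T_y\pm T_z$ and $T_\infty\pm T_x$ to be square roots of their values at $\mp2$. The signs can be chosen so that $(T_y\pm T_z)(T_\infty\pm T_x)=\omega_Y\pm\omega_Z$. Writing $T_\nu=\alpha_\nu+\alpha_\nu^{-1}$, we may take $\beta_{1,2}=\alpha_y\alpha_z^{\pm1}$ and $\beta_{3,4}=\alpha_x\alpha_\infty^{\pm1}$.

\emph{Step 2: the Galois action.}
Identify the profinite completion $\hat\Gamma$ with the geometric fundamental group of $M_{0,4}=\mathbb P^1\setminus\{0,1,\infty\}$, based at the tangent vector $\overrightarrow{01}$, and let $\gamma_0,\gamma_1,\gamma_\infty$ be its standard loops. An element $\sigma\in G_\Qb$ with cyclotomic character $\chi$ acts by
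\[
\gamma_0\mapsto\gamma_0^\chi,\qquad \gamma_1\mapsto f_\sigma(\gamma_0,\gamma_1)^{-1}\gamma_1^\chi f_\sigma(\gamma_0,\gamma_1),
\]
where $f_\sigma$ lies in the commutator subgroup. The fibration $M_{0,5}\to M_{0,4}$ gives an outer action of $\hat\Gamma\rtimes G_\Qb$ on $\hat\pi$. Here $\gamma_0$ acts as the Dehn twist along a curve $c$, which we take to be the curve with trace $X$. It cuts the sphere into two pairs of pants, with groups $\pi'=\langle c,a\rangle$ and $\pi''=\langle c,b\rangle$, where $a,b$ are boundary loops.

We use the known description of the Galois action at a maximally degenerate curve \cite{IM,IN,Na}: \emph{the outer action of $G_\Qb$ lifts to an action on $\hat\pi$ for which the isomorphisms}
\begin{equation}\label{pants}
\hat\Gamma\to\hat\pi',\ (\gamma_0,\gamma_1)\mapsto(c,a),\qquad\quad
\hat\Gamma\to\hat\pi'',\ (\gamma_0,\gamma_1)\mapsto(c^{-1},b)
\end{equation}
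\emph{are equivariant.} In terms of the usual generators $x_{ij}$ of $\pi_1(M_{0,5})$, the Galois group acts on each of the pairs $(x_{12},x_{23})$ and $(x_{45},x_{34})$ as it does on $(\gamma_0,\gamma_1)$. One obtains \eqref{pants} by forgetting the third point and setting $c=x_{12}x_{45}^{-1}$, $a=x_{23}$, $b=x_{34}$.

Choose $m\geq3$ prime to $p$ and divisible by the orders of the $\alpha_\nu$ and of all $\zeta$ such that $\zeta+\zeta^{-1}$ is a value of $O$. Let $K$ be the $m$th cyclotomic field. Representations over $k$ have finite image, so they extend to $\hat\pi$. An element $\sigma\in G_K$ sends each boundary loop to a conjugate of its $\chi$th power, and $\chi\equiv1\pmod m$. Hence $G_K$ acts on $S$. It normalizes $\hat\Gamma$, so it permutes the $\Lambda$-orbits.

Let $O_0=\Lambda P$. Since $\sigma(c)=c^\chi$, we have $V_X(\sigma O_0)=V_X(O_0)$. Now use a tangent vector at $1$ or at $\infty$ instead of $\overrightarrow{01}$. This multiplies $\sigma$ by an element of $\hat\Gamma$, so it does not change $\sigma O_0$, and it replaces $c$ by a curve giving $Y$ or $Z$. Thus $\sigma O_0$ and $O_0$ also have the same $V_Y$ and $V_Z$. Each coordinate is fixed by one of $x,y,z$, so a $\Lambda$-orbit has the same value sets as the $\Lb$-orbit containing it. It remains to show that $G_KP$ contains $\mu_{n_s}\cdot P$.

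\emph{Step 3: one pair of pants.}
Let $a_1,a_2$ be $m$th roots of unity with $a_1,a_2,a_1a_2\ne1$. Let $j(a_1,a_2)$ be the character by which $G_K$ acts on the line $H^1(\hat\Gamma,L)$, where $L:\hat\Gamma\to k^*$ sends $\gamma_1,\gamma_\infty$ to $a_1,a_2$. This line is the cohomology of a Kummer sheaf on $\mathbb P^1\setminus\{0,1,\infty\}$. So $j(a_1,a_2)$ is the reduction of a Jacobi sum character \cite{De}. By Weil's theorem \cite{We}, if $\xi\in\mathcal O_K$ is prime to $p$ and $\xi\equiv1\pmod{m^2}$, its value on the Artin symbol of $(\xi)$ is
\begin{equation}\label{weil}
\prod_{t\in(\Zb/m)^*}\sigma_t^{-1}(\xi)^{\lfloor\langle a_1^t\rangle+\langle a_2^t\rangle\rfloor}\pmod{\mathfrak p}.
\end{equation}
Here $\sigma_t$ raises the $m$th roots of unity to the power $t$, and $\langle\zeta\rangle\in(0,1)$ is the argument of $\zeta$ divided by $2\pi$. Other conventions replace $t$ by $-t$ in the exponent or invert $j$. Either change only inverts \eqref{Psi} below.

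Let $\rho:\hat\Gamma\to SL_2(k)$ be irreducible, with eigenvalues $\lambda^{\pm1},\alpha^{\pm1},\alpha'^{\pm1}$ on the three loops. Assume that these lie in $\mu_m$ and that $\lambda^2\ne1$. Put
\[
a_1=\lambda\alpha\alpha',\qquad a_2=\frac{\lambda}{\alpha\alpha'},\qquad a_3=\frac{\alpha}{\lambda\alpha'},\qquad a_4=\frac{\alpha'}{\lambda\alpha}.
\]
Their product is $1$, and by irreducibility none of them equals $1$. We claim that, for $\sigma\in G_K$, the representation $\rho\circ\sigma$ is conjugate to $\rho$ by a matrix that preserves the two eigenlines of $\rho(\gamma_0)$. Moreover, the ratio of its eigenvalues on the $\lambda$-line and the $\lambda^{-1}$-line is the value at $\sigma$ of
\begin{equation}\label{psi}
\psi=\bigl(j(a_1,a_2)/j(a_3,a_4)\bigr)^{\pm1},
\end{equation}
with a sign that does not depend on $\rho$.

To see this, let $L:\hat\pi\to k^*$ take the values $a_1,\dots,a_4$ on the boundary loops, the first two of which lie in $\pi'$. It is invariant under $\hat\Gamma\rtimes G_K$. This group therefore acts projectively on the plane $W=H^1(\hat\pi,L)$. The restriction to $\Gamma$ is the reduced Gassner representation \cite{Bi}. In it the three standard twists have eigenvalues $\{1,a_1a_2\}$, $\{1,a_1a_3\}$, $\{1,a_2a_3\}$, and their product is the scalar $a_1a_2a_3$. (The opposite convention inverts all these numbers.) Divide the twists by $\lambda$, $\alpha$ and $\alpha'^{-1}$ respectively. The resulting matrices lie in $SL_2(k)$, have product $1$, and have the same traces as $\rho$. So $W$ is projectively equivalent to $\rho$, and the action of $\sigma$ on $W$ provides the conjugating matrix. Since $L(c)=\lambda^{\pm2}\ne1$, the Mayer--Vietoris sequence gives
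\[
W=H^1(\hat\pi',L)\oplus H^1(\hat\pi'',L).
\]
The summands are the eigenlines of the twist along $c$. By \eqref{pants}, $G_K$ acts on them by $j(a_1,a_2)$ and $j(a_3,a_4)$. This proves the claim.

\emph{Step 4: gluing.}
Represent $P$ by $\rho$ with $\rho(c)=\diag(\lambda,\lambda^{-1})$. Since $s$ is regular, both $\rho|_{\pi'}$ and $\rho|_{\pi''}$ are irreducible. Let $\psi',\psi''$ be their characters \eqref{psi}. Then $\sigma$ conjugates the first restriction by $\diag(\psi',1)$. It conjugates the second by $\diag(1,\psi'')$, because there $\gamma_0$ corresponds to $c^{-1}$. Up to overall conjugation, $\sigma$ thus fixes $\rho|_{\pi'}$ and conjugates $\rho|_{\pi''}$ by $\diag(1,\Psi)$, where $\Psi=\psi'\psi''$.

Conjugating $\rho|_{\pi''}$ by $\diag(1,g)$ fixes $X$ and turns $Y$ into $C_0+C_1g+C_2g^{-1}$. Here $C_1C_2\ne0$ by irreducibility. The coordinate $u$ becomes a nowhere vanishing Laurent polynomial in $g$, so by \eqref{uv} it is multiplied by $g^{\pm1}$. Hence $\sigma P=\Psi(\sigma)^{\pm1}\cdot P$.

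For $\psi'$ we have $(a_1,a_2)=(\lambda\beta_1,\lambda\beta_1^{-1})$ and $(a_3,a_4)=(\lambda^{-1}\beta_2,\lambda^{-1}\beta_2^{-1})$. The same holds for $\psi''$ with $\beta_3,\beta_4$. The identity
\[
\lfloor\langle\lambda\beta\rangle+\langle\lambda\beta^{-1}\rangle\rfloor=\tfrac12+\tfrac12\sgn(\im\lambda)\sgn(\re\lambda-\re\beta)
\]
and \eqref{weil} show that $\Psi^{\pm1}$ sends the Artin symbol of $(\xi)$ to
\begin{equation}\label{Psi}
\prod_t\sigma_t^{-1}(\xi)^{h_s(t)}\pmod{\mathfrak p}.
\end{equation}
Let $F$ be the order of $p$ modulo $m$, and fix $t$ and $w\in\Fb_{p^F}^*$. By the Chinese remainder theorem, choose $\xi\equiv1\pmod{m^2}$ with $\sigma_t^{-1}(\xi)\equiv w\pmod{\mathfrak p}$ and $\xi\equiv1$ at all primes of $K$ above $p$ other than $\sigma_t\mathfrak p$. Then \eqref{Psi} is $w$ raised to the power
\[
\sum_{j=1}^Fh_s(tp^j)\,p^{F-j}=(p^F-1)H_s(t).
\]
As $w$ varies, we obtain the cyclic group whose order is the denominator of $H_s(t)$. As $t$ varies, these groups generate $\mu_{n_s}$.
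\end{proof}

\begin{eg}
For $\omega=(1,1,1)$, $D=0$, the orbit of the origin is exceptional orbit~8 of \cite{LT}, with values $0$ and $1$. The roots of $\Delta_X$ are $2$ and the three numbers $2\cos(2\pi j/7)$. Two of them lie above $1$ and two below $0$, so $h_s=0$ and $n_s=1$ for both values. On the Markoff surface, by contrast, $h_s(t)=\sgn\im\lambda^{2t}$ never vanishes.
\end{eg}

\subsection{Bounds on value sets}\label{ultra}
In this subsection and the next two we fix a sequence of primes tending to infinity and a nonprincipal ultrafilter. A sequence of points, orbits or integers, one for each prime, is treated as a single object. A statement about it is meant to hold for almost all indices, and ``bounded'' means bounded independently of the index.

The ultraproduct $\mathbf k$ of the fields $\bar\Fb_p$ is algebraically closed of characteristic zero, and $a\mapsto a^p$ is an automorphism of it. We use countable saturation: countably many conditions, each given by a sequence of sets, have a common solution if any finitely many of them do. For example, an unbounded set is not contained in a countable subfield of $\mathbf k$.

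The first lemma is the spreading-out argument also used in \cite{KN}.

\begin{lem}\label{bounded}
An orbit of bounded size is classical.
\end{lem}

\begin{proof}
It is a finite orbit over a countable algebraically closed subfield of $\mathbf k$. Embed this field in $\Cb$ and apply \cite[Theorem~1]{LT}. Each alternative in that theorem is expressed by finitely many polynomial equations over a ring of algebraic integers, so it holds for almost all indices.
\end{proof}

From now on $S$ is not the Cayley cubic. Fix a countable algebraically closed field $E\subset\mathbf k$ with $E^p=E$ that contains $\omega$ and $D$.

\begin{defn}
The \emph{level} of $s=\lambda+\lambda^{-1}$ is the rank of the subgroup of $\mathbf k^*/E^*$ generated by $\lambda,\lambda^p,\lambda^{p^2},\dots$
\end{defn}

Level zero means $s\in E$, so values of positive level are regular. The level is at least $J$ if and only if $\lambda,\dots,\lambda^{p^{J-1}}$ are multiplicatively independent modulo $E^*$.

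\begin{lem}\label{level}
If $s$ has level at least $J\ge1$, then $n_s\ge p^J/5$.
\end{lem}

\begin{proof}
Let $m$ be the least common multiple of the orders of $\lambda$ and the $\beta_i$, and choose $t$ uniformly in $(\Zb/m)^*$. Consider the joint distribution of the complex numbers $\lambda^{tp^j}$ and $\beta_i^{tp^j}$, $1\le j\le J$, and its limit along the ultrafilter.

The mean of $\zeta^t$ tends to $0$ as the order of the root of unity $\zeta$ tends to infinity. Any monomial in our numbers that involves the powers of $\lambda$ nontrivially lies outside $E$, and so has unbounded order. The limit distribution is therefore the product of Haar measure in the $\lambda$-variables and some measure $\nu$ in the $\beta$-variables.

The support of $\nu$ contains a point at which the four numbers $2\re\beta_i^{tp^J}$ are not $2,2,-2,-2$ in any order. Indeed, if $\beta_i^2\ne1$ for some $i$, then $|1-\beta_i^{2t}|^2$ has mean at least $1$, since its product over $t$ is a positive integer. If all $\beta_i=\pm1$, the excluded pattern would mean $\Delta_X=(X^2-4)^2$, which happens only on the Cayley cubic.

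Fix such a point. The expression for $h_s(tp^J)$ in \eqref{h}, as a function of the $J$th $\lambda$-variable, is nonzero on some open arc. It changes sign under complex conjugation, so it takes two different values on two open arcs. Choose the other $\lambda$-variables so that none of the signs in \eqref{h} vanishes. All the signs are locally constant near the two resulting points of the support. Hence there are $t,t'$ with
\[
h_s(tp^j)=h_s(t'p^j)\quad(1\le j<J),\qquad h_s(tp^J)\ne h_s(t'p^J).
\]
For $p>5$ this gives $0<|H_s(t)-H_s(t')|\le5p^{-J}$.
\end{proof}

\subsection{Recovering the field}
Let $O$ be an unbounded orbit with $|O|\le p^A$, where $A$ is a constant. One of its value sets is unbounded, so $O$ has a value of positive level. By Lemmas~\ref{key} and~\ref{level}, a value of $X$ of level at least $J$ forces
\begin{equation}\label{many}
|V_Y(O)|\ge n_s/2\ge p^J/10 .
\end{equation}
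Hence the values of $O$ have a largest level $J$, with $1\le J\le A$. Put $q=p^J$.

\begin{lem}\label{field}
The orbit $O$ has type $(q,\ep)$ for some $\ep$. Each of its value sets has elements of level $J$ outside any countable subfield of $\mathbf k$. If $P\in O$ and $s=X(P)$ has level $J$, then there is $\delta=\pm1$ such that $\mu_{n_s}\cap\mu_{q-\delta}$ has bounded index in $\mu_{q-\delta}$ and
\begin{equation}\label{frob}
\Fr_{q,\ep}(g\cdot P)=g^{\delta q}\cdot P\qquad\text{for all }g\in\mathbf k^* .
\end{equation}
\end{lem}

\begin{proof}
After permuting coordinates, choose $P\in O$ with $s=X(P)$ of level $J$. Let $E'\supset E$ be any countable algebraically closed field with $E'^p=E'$ that contains the coordinates of $P$.

\emph{Step 1: a generic element of $\mu_{n_s}$.}
Let $I\subset\Zb[T]$ be the ideal of polynomials $M$ for which $n_s/\gcd(n_s,M(p))$ is bounded. The group $B=\Zb[T]/I$ is torsion free. Let $e_j\in B$ be the class of $T^j$. All $e_j$ are nonzero, and $e_0,\dots,e_{J-1}$ are independent by Lemma~\ref{level}.

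There is $g\in\mu_{n_s}$ such that $M\mapsto g^{M(p)}$ embeds the group algebra $E'[B]$ in $\mathbf k$. By saturation it suffices to satisfy finitely many of the required conditions. Finitely many conditions $g^{M(p)}=1$, $M\in I$, hold on the subgroup of $N$th powers in $\mu_{n_s}$, for a bounded $N$. Since $E'[B]$ is a domain, finitely many nonvanishing conditions reduce to one. Distinct elements of $B$ give distinct characters of that subgroup, so linear independence of characters provides a solution.

\emph{Step 2: the element $g$ satisfies $g^q=g^{\pm1}$.}
Put $g_j=g^{p^j}$ and $r_j=Y(g\cdot P)^{p^j}$. By \eqref{uv},
\[
r_j=c_j+u_jg_j+v_jg_j^{-1},\qquad c_j,u_j,v_j\in E',\quad u_jv_j\ne0 .
\]
Write $r_j=\vartheta_j+\vartheta_j^{-1}$ with $\vartheta_j=\vartheta_0^{p^j}$. The elements $r_0,\dots,r_{J-1}$ are algebraically independent over $E'$, and hence so are $r_1,\dots,r_J$. By Lemma~\ref{key}, $r_0\in V_Y(O)$. Its level is therefore exactly $J$, and there is a relation
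\begin{equation}\label{rel}
\vartheta_0^{\ell_0}\cdots\vartheta_J^{\ell_J}\in E^*,\qquad \ell_j\in\Zb,\quad \ell_0\ell_J\ne0 .
\end{equation}

By \eqref{Q}, the Laurent polynomial $r_0\mp2$ in $g_0$ has a double zero only if $Q(s,\pm2)=0$. As $s\notin E$, this means that $Y=\pm2$ is a double line, which can happen for at most one sign. So the number $n$ of simple zeros of $r_0^2-4$ is $2$ or $4$, and any other zero is double. The same holds, with the same $n$, for $r_J^2-4$ as a function of $g_J$.

The elements $g_0,\dots,g_J$ and their inverses generate a Laurent polynomial ring over $E'$. Choose its variables so that $g_0=w^a$, with $w$ one of the variables and $a>0$. Let $w=w_0$ be one of the $an$ simple zeros of $r_0^2-4$. If $g_j$ is not a power of $w$, then $r_j^2-4$ is a unit along the divisor $w=w_0$. This applies to $0<j<J$. Suppose that $r_J^2-4$ had even order along this divisor. Then its inertia group, in the multiquadratic extension generated by the $\vartheta_j$, would invert $\vartheta_0$ and fix $\vartheta_1,\dots,\vartheta_J$. This contradicts \eqref{rel}. Hence $g_J=w^b$ for some $b$, and $w_0$ is a simple zero of $r_J^2-4$.

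Now $\vartheta_J$ is algebraic over $E'(r_0)$, so $\ell_j=0$ for $0<j<J$. The inertia argument therefore applies with $0$ and $J$ exchanged. It shows that $r_0^2-4$ and $r_J^2-4$ have the same simple zeros in $w$. Thus $an=|b|n$, that is, $g^q=g^\delta$ with $\delta=\pm1$. In particular $T^J-\delta\in I$. Together with $n_s\ge q/5$, this proves the assertion about the index.

\emph{Step 3: rationality.}
Since their discriminants have the same simple zeros, $\vartheta_0$ and $\vartheta_J$ generate the same quadratic extension of $E'(g)$. Both have order $\pm1$ at the places above $g=\infty$. So $|\ell_0|=|\ell_J|$ and $\vartheta_J=C\vartheta_0^{\pm1}$ with $C\in E'$. The involution of the extension inverts both elements, whence $C=\pm1$. We conclude that $Y(g\cdot P)^q=\ep_YY(g\cdot P)$ for a sign $\ep_Y$. In the same way $Z(g\cdot P)^q=\ep_ZZ(g\cdot P)$. Put $\ep_X=\ep_Y\ep_Z$.

Let $(u,v)$ be the coordinates of $P$, and compare coefficients of the transcendental element $g$ in these two identities. We find
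\[
c_Y^q=\ep_Yc_Y,\qquad c_Z^q=\ep_Zc_Z,\qquad \lambda^q=\ep_X\lambda^\delta,\qquad
(u^q,v^q)=\begin{cases}\ep_Y(u,v),&\delta=1,\\ \ep_Y(v,u),&\delta=-1.\end{cases}
\]
This gives \eqref{frob}; in particular $\Fr_{q,\ep}$ fixes $P$. By \eqref{centre}, $\omega_Y^q=\ep_Y\omega_Y$ and $\omega_Z^q=\ep_Z\omega_Z$. Equation \eqref{S} at $P$ then gives
\begin{equation}\label{last}
(\omega_Xs+D)^q=\omega_Xs+D .
\end{equation}

The field $E'$ was arbitrary, so $V_Y(O)$ and $V_Z(O)$ have elements of level $J$ outside any countable field. Starting from one of them, we obtain the same for $V_X(O)$. We may therefore assume that a second value $s'\neq s$ of level $J$ in $V_X(O)$ has the same sign $\ep_X$ as $s$. Then \eqref{last} for $s$ and $s'$ gives $\omega_X^q=\ep_X\omega_X$ and $D^q=D$. So $\Fr_{q,\ep}$ fixes $\omega$, and with it all points of $O$. By \eqref{many}, no smaller $q$ has this property. Finally, the signs produced by any other choice of $P$ are read off from nonzero values of $O$, so they agree with $\ep$.
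\end{proof}

\subsection{Common values of two orbits}\label{common}

\begin{lem}\label{join}
Let $O_1,O_2$ be unbounded orbits on $S$ of the same type $(q,\ep)$, where $q=p^J$ and $J$ is constant. Suppose that $Y$ is not degenerate. Then $V_Y(O_1)\cap V_Y(O_2)$ contains a regular value $r=\lambda+\lambda^{-1}$, where $\lambda$ has order $q+1$ if $\ep_Y=1$ and order $2(q+1)$ if $\ep_Y=-1$. If $\ep=1$ and $\Delta_Y$ is not the square of a polynomial, one can also require $\Delta_Y(r)$ to be a nonsquare in $\Fb_q$.
\end{lem}

\begin{proof}
Both orbits have at most $2q^2$ points, so Lemma~\ref{field} applies. Choose $P_i\in O_i$ such that $s_1=X(P_1)$ and $s_2=X(P_2)$ have level $J$ and are algebraically independent over $E$. Let $\delta_i$ be the sign and $N_i$ the bounded index given by that lemma. By Lemma~\ref{key},
\begin{equation}\label{inV}
Y(w^{N_i}\cdot P_i)\in V_Y(O_i)\qquad\text{for all }w\in\mu_{q-\delta_i}.
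\end{equation}
Let $d$ be a squarefree divisor of $q+1$, taken odd if $\ep_Y=-1$. Over $\bar\Fb_p$, form the fibre product $C_d$ of the following covers of the $r$-line:
\[
r=Y(w_1^{N_1}\cdot P_1),\qquad r=Y(w_2^{N_2}\cdot P_2),\qquad r=\vartheta^d+\vartheta^{-d}.
\]
For the last assertion of the lemma we add a fourth cover $w_3^2=a\Delta_Y(r)$, with $a$ a nonsquare in $\Fb_q$, provided that $\Delta_Y$ has a root of odd multiplicity other than $\pm2$. If there is no such root, then $\Delta_Y=(Y^2-4)(Y-b)^2$. The extra requirement then holds automatically, since $\lambda-\lambda^{-1}\notin\Fb_q$ for $\lambda\in\mu_{q+1}\setminus\{\pm1\}$.

All these covers are tame and Galois. The finite branch points of the third are $\pm2$. The fourth has a branch point that the third lacks, and all its branch points lie in $E$. Those of the first two are the roots of $Q(s_1,r)$ and $Q(s_2,r)$. Since $Y$ is not degenerate, a root of $Q(s_i,r)$ lies outside $E$ and has the same algebraic closure over $E$ as $s_i$. These two pairs of branch points are thus disjoint from each other and from $E$. The affine line has no nontrivial tame unramified cover, so the covers are linearly disjoint and $C_d$ is irreducible. It has degree $O(d)$ and boundedly many branch points, and hence genus $O(d)$.

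By \eqref{frob}, the map
\[
(w_1,w_2,\vartheta,w_3)\mapsto(w_1^{\delta_1q},\,w_2^{\delta_2q},\,\ep_Y\vartheta^{-q},\,w_3^q)
\]
preserves $C_d$. It is the Frobenius map of an $\Fb_q$-form of this curve, so by Weil's bound it has $q+O(d\sqrt q)$ fixed points. At these points $w_i\in\mu_{q-\delta_i}$ for $i=1,2$, $w_3\in\Fb_q$ and $\vartheta^{q+1}=\ep_Y$.

Let $R(\lambda)$ be the bounded number of such $(w_1,w_2,w_3)$ lying above $r=\lambda+\lambda^{-1}$. The map $\vartheta\mapsto\vartheta^d$ is $d$-to-one on the solutions of $\vartheta^{q+1}=\ep_Y$, so the sum of $R$ over its image is $q/d+O(\sqrt q)$. By inclusion and exclusion, the sum of $R(\lambda)$ over the $\lambda$ of the required order is at least
\[
q\prod_{\ell\mid q+1,\ \ell\text{ prime}}(1-\ell^{-1})-q^{1/2+o(1)} .
\]
This is unbounded, so $R(\lambda)>0$ for some such $\lambda$ with $r$ regular. Now apply \eqref{inV}.
\end{proof}

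\subsection{List of finite orbits}
We return to a single prime $p$ and collect the results.

\begin{thm}\label{main}
For every $f\ge1$ there is $p_0(f)$ with the following property. Let $p>p_0(f)$. The orbits of $\Lb$ in $\bar\Fb_p^{\,3}$ that have type $(q,\ep)$ with $q\le p^f$, or that have at most $p^{2f+1}$ points, are classical except for the following.

For each $q=p^J$ with $J\le f$, each $\ep\in K_4$, and each surface $S$ other than the Cayley cubic with $\ep\omega^q=\omega$ and $D^q=D$, there are exactly $N$ nonclassical orbits of type $(q,\ep)$ on $S$, where
\begin{itemize}
\item $N=1$ if $\ep\ne1$ or if no coordinate is degenerate;
\item $N=2$ if $\ep=1$ and one coordinate is degenerate;
\item $N=4$ if all three coordinates are degenerate, which forces $\ep=1$.
\end{itemize}
Each of these orbits has $q^2/N+O_f(q)$ points. When $N>1$, they are distinguished by the quadratic characters of the functions $2-\eta X$ attached to the double lines $X=2\eta$, and likewise for $Y$ and $Z$.
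\end{thm}

\begin{proof}
Suppose there are counterexamples with $p\to\infty$, and use the conventions of Subsection~\ref{ultra}. Off the Cayley cubic, classical orbits have at most 72 points. By Lemma~\ref{bounded}, ``nonclassical'' therefore means ``unbounded''. By Lemma~\ref{field}, a nonclassical orbit with at most $p^{2f+1}$ points has type $(p^J,\ep)$ with $J$ constant. It suffices to establish the description for every constant $J$, since the formula for the size then forces $J\le f$.

By Lemma~\ref{conic}(1), each regular conic $X=s$ with $s^q=\ep_Xs$ has $q\pm1$ fixed points of $\Fr_{q,\ep}$. So $S$ has $q^2+O(q)$ fixed points. Only $O(q)$ of them have a type with smaller $q$. Only $O(q)$ are classical: orbits~I satisfy $2X+YZ=\omega_X$, and $S$ carries boundedly many other classical orbits. Note also that a coordinate with sign $-1$ in $\ep$ is not degenerate, since $\Fr_{q,\ep}$ would carry its double line to a second one.

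Let $O_1,O_2$ be nonclassical orbits of type $(q,\ep)$. There are four cases.

(a) \emph{$\ep\ne1$.} We may assume $\ep_Y=-1$. By Lemma~\ref{join} and Lemma~\ref{conic}(2), both orbits meet a conic $Y=r$ whose $\Fr_{q,\ep}$-fixed points lie in one orbit. So $O_1=O_2$.

(b) \emph{$\ep=1$ and no coordinate is degenerate.} By Lemma~\ref{deg}(2), $\Delta_Y$ is not a square. Lemma~\ref{join} and Lemma~\ref{conic}(3) give $O_1=O_2$.

(c) \emph{$\ep=1$ and only $X$ is degenerate.} After a sign change, the double line is $X=2$. By Lemma~\ref{deg}(3) each orbit has a sign, namely the quadratic character of $2-X$. Each sign accounts for $q^2/2+O(q)$ points. By Lemma~\ref{join}, $O_1$ and $O_2$ meet a regular conic $Y=r$ whose rational points form two orbits of $xz$. The function $2-X$ has simple poles on this conic, so its quadratic character takes both signs there, by Weil's bound. The two orbits of $xz$ thus have opposite signs. Hence $O_1=O_2$ whenever their signs agree.

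(d) \emph{All coordinates are degenerate.} Normalize $\omega=(a,a,a)$ as in Lemma~\ref{deg}(1). Equation \eqref{S} becomes
\[
(2-X)(2-Y)(2-Z)=(X+Y+Z-2-a/2)^2 .
\]
Let $S_1$ be the surface with $\omega=0$ and $D=4-a/2$. It is not the Cayley cubic and has no degenerate coordinate. The map $(X_1,Y_1,Z_1)\mapsto(2-X_1^2,2-Y_1^2,2-Z_1^2)$ identifies $S$ with $S_1/K_4$. It commutes with $\Lb$. For instance, if $X_1'=-X_1-Y_1Z_1$, then $X_1^2+X_1'^2=YZ+4-a$. An orbit on $S$ has type $(q,1)$ exactly when its lifts have type $(q,\ep')$ for some $\ep'$. The element $\ep'$ records the quadratic characters of $2-X$, $2-Y$ and $2-Z$. By (a) and (b), each of the four choices of $\ep'$ gives one nonclassical orbit on $S_1$. That orbit is stable under $K_4$, so its image has $q^2/4+O(q)$ points.
\end{proof}

Taking $f=1$ gives the exact order of the gap above the list of \cite{LT}.

\begin{cor}
Every nonclassical orbit in $\bar\Fb_p^{\,3}$ has at least $p^2/4-O(p)$ points, with an absolute implied constant. For all large $p$ there are nonclassical orbits with $p^2/4+O(p)$ points.
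\end{cor}

\section{Markoff surfaces modulo every prime}

Let now $\omega=0$ and $D\in\Fb_p\setminus\{4\}$, and consider orbits in $S(\Fb_p)$. In this case Lemma~\ref{key} can be made explicit, and neither ultraproducts nor a sieve are needed. We have
\[
\Delta_X=(X^2-4)(X^2-D),\qquad Q(s,r)=(s^2-4)r^2-4(s^2-D).
\]
Write $D=(\beta+\beta^{-1})^2$. For regular $s=\lambda+\lambda^{-1}$, formula \eqref{h} gives $|h_s(t)|=1$ if $|\re\lambda^t|>|\re\beta^t|$, and $h_s(t)=0$ otherwise. Call $s\in\Fb_p$ \emph{free} if it is regular and $h_s$ is not identically zero. Let $\tilde s$ and $\tilde D$ be the complex numbers $\lambda+\lambda^{-1}$ and $(\beta+\beta^{-1})^2$ formed from the lifts of $\lambda$ and $\beta$.

\begin{lem}\label{free}
Let $p\ge5$. If $s\in V_X(O)$ is free, then $V_Y(O)$ contains every $r\in\Fb_p$ for which $Q(s,r)$ is a square in $\Fb_p$, zero included.
\end{lem}

\begin{proof}
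We have $\lambda^p=\lambda^\delta$ with $\delta=\pm1$, and $\beta^{2p}=\beta^{\pm2}$. Hence $h_s(tp)=\delta h_s(t)$ and $H_s(t)=\delta h_s(t)/(p-\delta)$. So $n_s=p-\delta$. A free value has $\lambda^4\ne1$, so $\delta$ is the sign in Lemma~\ref{conic}(1). Thus $\mu_{n_s}$ is transitive on the rational points of the conic $X=s$, and Lemma~\ref{key} applies.
\end{proof}

\begin{lem}\label{schwarz}
Let $s\ne0$ be regular and not free. Then one of the following holds, where $\tau,\tau'$ are the roots of $\tau^2=\tau+1$ in either order:
\begin{center}
\begin{tabular}{c|l|c}
$\tilde D$ & possible $\tilde s$ & order of $\langle\beta,-1\rangle$\\ \hline
$2$ & $\pm1$ & $8$\\
$3$ & $\pm1,\ \pm\sqrt2,\ \pm\tau,\ \pm\tau'$ & $12$\\
$2+\tau$ & $\pm1,\ \pm\tau$ & $20$
\end{tabular}
\end{center}
In particular, at most $13$ elements of $\Fb_p$ are not free. For $D=0$ they are $0$ and $\pm2$.
\end{lem}

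\begin{proof}
The inequality $\tilde s^2<\tilde D<4$ holds under every Galois conjugation. Consider a pair in $SL_2(\Cb)$ with traces $\tilde s,\tilde s$ whose product has trace $\tilde D-2$. Since
\[
\kappa(\tilde D-2;\tilde s,\tilde s)=(4-\tilde D)(\tilde s^2-\tilde D)<0,
\]
this pair and all its Galois conjugates are irreducible and can be conjugated into $SU(2)$. The traces in the group it generates are integers of a fixed number field with bounded conjugates. There are finitely many of them, so the group is finite. It is not binary dihedral, because neither generator has trace $0$. It is therefore binary tetrahedral, octahedral or icosahedral, and $\tilde s$ and $\tilde D-2$ lie in $\{0,\pm1,\pm\sqrt2,\pm\tau,\pm\tau'\}$. Imposing $\tilde s^2<\tilde D$ on all conjugates leaves the table.
\end{proof}

\begin{lem}\label{nofree}
For $p>6^4$, an orbit without free values is classical. For $D=0$ and $p\ge5$, the only such orbit is the origin.
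\end{lem}

\begin{proof}
The conic $X=\pm2$ is $(Y\pm Z)^2=D-4\ne0$. On each of its two lines $zy$ is a nonzero translation, so that $Y$ would take all values in $\Fb_p$. Hence $\pm2$ is not a value of the orbit.

Suppose the orbit has a point with $X^2=D$ and $(Y,Z)\ne(0,0)$. In \eqref{uv} we may assume $v=0$ and $u\ne0$, and $\lambda=\pm\beta^{\pm1}$. All the numbers $\lambda^{2j}u$ and $-\lambda^{2j+1}u$ are values of the orbit. The set of nonfree values is stable under negation, so it contains a coset of $\langle\beta,-1\rangle$ that avoids $0$ and $\pm2$. This coset has at least $4$ elements, and it has $8$, $12$, $20$ elements in the three cases of Lemma~\ref{schwarz}. But the number of nonfree values other than $0,\pm2$ is at most $4$, $10$, $6$ in those cases, and at most $2$ otherwise. This is a contradiction.

So either the orbit lies on a coordinate axis and has the form I or II, or all its values are regular. For $D=0$ this proves the lemma, since regular values are then free. In general, lift each regular value $s$ to $\tilde s\in\Zb[\sqrt2,\tau]$. Each relation $X+X'+YZ=0$ between a point and its image under $x$ lifts to an element of $\mathfrak p$ of degree at most $4$, all of whose conjugates have absolute value less than $6$. Its norm is divisible by $p$ and smaller than $6^4$ in absolute value, so the element is zero. The same holds for $y$ and $z$. The orbit is thus the reduction of a finite complex orbit, and it is classical by \cite[Theorem~1]{LT}.
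\end{proof}

\begin{thm}\label{markoff}
Let $p\ge5$ be any prime, and let $D\in\Fb_p\setminus\{4\}$. The nonclassical solutions of $X^2+Y^2+Z^2+XYZ=D$ in $\Fb_p^3$ form at most one orbit of $\Lb$. For $D=0$, the group $\Lb$ is transitive on the nonzero solutions.
\end{thm}

\begin{proof}
For $p\le6^4$ we have $p^2-1<24504480$, and the first assertion is contained in \cite[Theorem~1.1]{Ma}. For $p<29$, the second is part of the same theorem and of the computations in \cite{Ba}. We may therefore assume that $p>6^4$, or that $D=0$ and $p\ge29$. Let $n$ be the number of nonfree values. By Lemma~\ref{schwarz}, in both cases
\begin{equation}\label{room}
(p-3-2\sqrt p)/4>n .
\end{equation}
By Lemma~\ref{nofree}, it suffices to show that there is only one orbit having a free value.

Choose a free $s_0=\lambda_0+\lambda_0^{-1}$ such that $-\lambda_0$ generates $\Fb_p^*$. For $D=0$ any generator will do. For $p>6^4$, the generators give at least $\sqrt{p-1}/2>13$ values $s_0$, so one of them is free.

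Let $O$ have a free value. By Lemma~\ref{free}, its other two value sets have at least $(p-1)/2>n$ elements. Hence $V_X(O)$ contains a free value $s$. The quadratics $Q(s,r)$ and $Q(s_0,r)$ in $r$ have simple roots, and they are either equal or coprime. By the Hasse bound, at least $(p-3-2\sqrt p)/4$ elements $r\in\Fb_p$ make both of them squares. By \eqref{room}, one such $r$ is free. Since $Q$ is symmetric, two applications of Lemma~\ref{free} give $r\in V_Y(O)$ and then $s_0\in V_X(O)$.

Let $\iota$ exchange $Y$ and $Z$; it normalizes $\Lb$. On the conic $X=s_0$ the map $z\iota$ multiplies $u$ by $-\lambda_0$. It is therefore transitive on the $p-1$ rational points of the conic, and its square is $zy$. So the only orbits having a free value are $O$ and $\iota O$.

We finish with a fixed point argument, as in \cite{Ma,Ji}. The points of $S$ fixed by $\iota$ satisfy $(X+2)Y^2=D-X^2$. The cubic $(X+2)(D-X^2)$ is a square for at least $(p-2\sqrt p)/2>n$ values of $X\in\Fb_p$, and one of them is free. This gives a point of $O\cup\iota O$ fixed by $\iota$. Hence $O=\iota O$.
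\end{proof}

\begin{rmk}
After the substitution $(X,Y,Z)\mapsto(-3X,-3Y,-3Z)$, the case $D=0$ is Baragar's conjecture. Consequently, for $p\geq5$ every solution of $X^2+Y^2+Z^2=3XYZ$ modulo $p$ lifts to an integer solution. For $p\ge29$ our proof of this case uses no computer calculation. For $D\ne0$ it relies on the computer-assisted theorem of \cite{Ma} when $p\le1296$.

For $p>1296$ the classical points are the nonessential triples of \cite[\S11]{MW}. Theorem~\ref{markoff} therefore completes the proof of the $Q$-classification conjecture of McCullough and Wanderley over prime fields. Martin \cite{Ma} has shown that this conjecture implies their conjectures on Nielsen classes of generating pairs of $SL_2(\Fb_p)$. In the same way, Theorem~\ref{main} gives the $Q$-classification conjecture over $\Fb_{p^f}$ for $p>p_0(f)$.
\end{rmk}

\end{document}
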